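\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\re}{Re}
\newcommand{\bC}{\mathbf C}
\newcommand{\bR}{\mathbf R}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\sH}{\mathsf H}
\newcommand{\tY}{{\widetilde Y}}
\newcommand{\tH}{\widetilde{\mathcal H}}
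\newcommand{\tM}{\widetilde M}
\newcommand{\ttau}{\tilde\tau}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{Kuznetsov components and birational types of cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth cubic fourfolds which have equivalent Kuznetsov components and birational Fano varieties of lines, but are not birational. This disproves a conjecture of Huybrechts and a conjecture of Brooke, Frei, and Marquand. The examples come from a birational Torelli theorem: a cubic fourfold whose lattice of middle Hodge classes has rank two and large discriminant is birational to no other smooth cubic. The proof extracts from quantum cohomology a birational invariant with values in the Picard group of a Shimura curve.
\end{abstract}

\maketitle

\section{Introduction}

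Let $X\subset\bP^5$ be a smooth complex cubic fourfold. Its Kuznetsov component $\cC_X$ is defined by the semiorthogonal decomposition
\[
\mathrm{Perf}(X)=\langle\cC_X,\cO_X,\cO_X(1),\cO_X(2)\rangle .
\]
Perry's work \cite{perry} on the Hochschild cohomology of such categories is motivated by the question of how much geometry they retain, and especially by the birational geometry of cubic fourfolds. He shows that a quartic fourfold and its Kuznetsov component have the same first order deformations. For a cubic fourfold the category has two extra deformation parameters, and nonisomorphic cubics can have equivalent Kuznetsov components.

Huybrechts conjectured that $\cC_X$ nevertheless determines $X$ up to birational equivalence \cite[Chapter 7]{huy-book}. Brooke, Frei, and Marquand conjectured that two cubics are birational whenever their Fano varieties of lines $F(X)$ are birational \cite{BFM}. Supporting examples appear in \cite{FL,BFM,BM}, and both conjectures are recorded as open in \cite{JMM}. We show that both are false.

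Say that $X$ has \emph{type $d$} if $H^{2,2}(X,\bZ)$ has rank $2$ and discriminant $d$. The very general member of the Hassett divisor of discriminant $d$ has type $d$.

\begin{theorem}\label{thm-main}
Let $X$ be a smooth cubic fourfold of type $d$. Assume that $d$ is sufficiently large, or that $d\in\{170,506\}$. Then every smooth cubic fourfold birational to $X$ is isomorphic to $X$.
\end{theorem}

Some condition on $d$ is needed, since the conclusion fails for $d=14$ and $d=20$ \cite{FL}. We do not make the threshold explicit in general. When $X$ has an associated K3 surface, $d\ge2744$ suffices.

\begin{corollary}\label{cor-main}
Let $d=2pp'$, where $p\ne p'$ are primes congruent to $11$ modulo $12$. Assume that $d=506$ or that $d$ is sufficiently large. For a very general cubic fourfold $X$ of type $d$, there is a smooth cubic fourfold $X'$ such that $\cC_X\simeq\cC_{X'}$ and $F(X)$ is birational to $F(X')$, but $X$ is not birational to $X'$.
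\end{corollary}

The obstruction is as follows. Let $\Lambda$ be the Mukai lattice of a cubic $X$ of type $d$, and let $N\subset\Lambda$ be its lattice of Hodge classes, which has signature $(2,1)$. Set
\[
\mathfrak h=\{[\ell]\in\bP(N_\bC): \ell^2=0,\ \ell\cdot\bar\ell\ne0\},\qquad B=G\backslash\mathfrak h,
\]
where $G$ is the group of Hodge isometries of $\Lambda$. Thus $\mathfrak h$ is a pair of half-planes, and $B$ is a modular or Shimura curve. Write $\overline B$ for its smooth compactification. A cusp is \emph{standard} if its isotropic vector lies in a hyperbolic plane $U\subset N$. The complement $A_2\subset N$ of the primitive cohomology gives a point $P_X\in B$, which determines $X$ by the Torelli theorem.

\begin{theorem}\label{thm-invariant}
To each smooth projective fourfold $W$ birational to $X$ one can attach a class $a(W)\in\Pic(\overline B)$, such that $a(X)=[P_X]$ and $a(W)-a(X)$ is an integral combination of standard cusps.
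\end{theorem}

The class $a(W)$ is a limit of the K\"ahler periods of the summands of the quantum connection of $W$ whose lattice is $\Lambda$. The main difficulty is to show that these periods lie in $\mathfrak h$ on a whole neighborhood of the large radius limit, since the blowup formula only describes a corner of that neighborhood. We do this by showing that positivity of the $tt^*$ metric along the Euler flow spreads from any open set, by pseudoconvexity.

\subsection*{Related work}
Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY} introduced the use of summands of the quantum connection, or atoms, as birational invariants, and proposed equipping them with integral structures. Their theory rests on Iritani's blowup theorem \cite{Ir-blowup,Ir-notes}. It proves the irrationality of the very general cubic fourfold; see \cite{guere} for special cubics. Kuznetsov's rationality conjecture was disproved in \cite{openai}. These results compare a cubic with $\bP^4$. The cubics compared here have Hodge isometric Mukai lattices and the same Gromov--Witten invariants.

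Lemma~\ref{lem-lattice} refines a computation of Shen and Shoemaker \cite{SS}. Riemann--Hilbert arguments were used in the semisimple case by Cotti \cite{cotti} for convergence, and by Dubrovin \cite{dub} for the $tt^*$ equations. Our use of $tt^*$ geometry builds on \cite{hertling,HS,Ir-tt,moch}.

\subsection*{Organization of the paper}
We fix notation in \S\ref{sec-prelim} and study positivity in \S\ref{sec-pol}. Blowups are treated in \S\ref{sec-blowup}, and surfaces and cubics in \S\ref{sec-good}. Theorem~\ref{thm-invariant} is proved in \S\ref{sec-inv}, and the remaining results in \S\ref{sec-app}.

\section{Preliminaries on quantum connections}\label{sec-prelim}

All varieties are smooth, projective, connected, and of dimension at most $4$.

\subsection{The connection and its lattice}
Let $Y$ have dimension $n$. Write $H(Y)$ for its even cohomology, and $\sH(Y)\subset H(Y)$ for the complex span of the rational Hodge classes. Let $K(Y)$ be topological $K^0$ modulo torsion, with its Hodge structure and its unimodular Euler form $\chi$.

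We consider the quantum product at parameters $\tau=\tau_0+\tau_2+\tau'\in\sH(Y)$, where $\tau'$ has degree at least $4$. Novikov variables are set to $1$ unless indicated. We call $Y$ \emph{convergent} if the coefficient of $e^{\tau_2\cdot\beta}(\tau')^a$ in each structure constant is bounded by $C^{1+\omega\cdot\beta+|a|}$, for some $C$ and some ample class $\omega$. In that case let $D\subset\sH(Y)$ be the domain of absolute convergence. It is connected and pseudoconvex.

The quantum connection on the trivial $H(Y)$-bundle over $D\times\bC_z$ is
\[
\nabla_\alpha=\partial_\alpha+z^{-1}\alpha\star,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}\mathcal E\star+\mu .
\]
Here $\mathcal E$ is the Euler field and $\mu=(\deg-n)/2$. The Poincar\'e pairing between the fibers at $-z$ and $z$ is flat. The connection commutes with the Hodge group, so it splits along $H(Y)=\sH(Y)\oplus\sH(Y)^\perp$.

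Let $L(\tau,z)$ be the standard fundamental solution, and put $\Ch=(2\pi i)^{\deg/2}\mathrm{ch}$. The sections
\[
s(V)=(2\pi)^{-n/2}L(\tau,z)\,z^{-\mu}z^{c_1(Y)}\,\hG_Y\Ch(V)
\]
identify $K(Y)$ with a lattice of flat sections, on which the pairing is $\chi$ \cite{Ir-int}. Translating $\tau_2$ by $2\pi i\NS(Y)$ amounts to tensoring by line bundles.

The \emph{Euler flow} is $\tau(t)=tc_1(Y)+\sum_k e^{(1-k)t}\tau_{2k}$. It preserves $D$. The connection at $\tau(t)$, with its lattice, is isomorphic to the pullback of the connection at $\tau$ under $z\mapsto e^{-t}z$.

\subsection{Blocks}
Let $D^\circ\subset D$ be the locus where $\mathcal E\star$ has the largest number of distinct eigenvalues. It is the complement of a proper analytic subset. Over $D^\circ$ the connection splits formally along $z=0$ as $\bigoplus_u e^{-u/z}\otimes\cR_u$, where $u$ runs over the eigenvalues. The $\bC[[z]]$-modules $\cR_u$ are the \emph{blocks}. If the blocks are regular singular over a nonempty open set, then they are so over $D^\circ$, because regularity is a closed analytic condition. Assume this is the case.

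We recall the Stokes decomposition; see \cite[\S8]{HS} and \cite[\S2]{GGI}. A closed half-plane $\Sigma\subset\bC_z$ is \emph{generic} if $\re((u-u')/z)\ne0$ on its boundary rays for all $u\ne u'$. The formal splitting lifts uniquely over such a $\Sigma$. After choosing $\log z$, it gives
\[
K(Y)_\bC=\bigoplus_u V_u,\qquad V_u=\{V: e^{u/z}s(V)\text{ has moderate growth in }\Sigma\},
\]
and identifies $V_u$ with the solution space of $\cR_u$. This decomposition is semiorthogonal for $\chi$. It is locally constant while $\Sigma$ stays generic, and it changes by mutations when $\Sigma$ is rotated.

We call it \emph{integral} if $K(Y)=\bigoplus_u(V_u\cap K(Y))$. The summands are then unimodular, so mutations preserve integrality and induce Hodge isometries of summands. Hence integrality for one pair $(\tau,\Sigma)$ implies it for all pairs. Each block then has a flat Hodge lattice $\Lambda_u=(V_u\cap K(Y),-\chi)$.

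Suppose that $\chi$ is symmetric on $\Lambda_u$, so that $\cR_u$ has trivial monodromy in $z$. Then $\cR_u\subset\Lambda_{u,\bC}((z))$. We say that the block has \emph{K3 type} if $\cR_u\subset z^{-1}\Lambda_{u,\bC}[[z]]$ and, for general $\tau$, the coefficients of $z^{-1}$ of its elements form a line $\ell_u$ in the span of the Hodge classes. This line is the \emph{period} of the block. It varies holomorphically where it is defined. Being of K3 type is preserved by analytic continuation in $D^\circ$.

\subsection{Twistor structures}
By a \emph{TERP structure} $\cH$ we mean one of weight zero \cite{hertling,HS}. It consists of a holomorphic bundle on $\bC_z$, a connection with a pole of order at most two at $0$, a flat real structure on $\bC^*$, and a compatible flat pairing. The example we need is the summand $\sH(Y)$ of the quantum connection at $\tau$.

The real structure $\kappa$ glues $\cH$ to its conjugate along $|z|=1$, giving the \emph{twistor bundle} on $\bP^1$. If this bundle is trivial, $\cH$ is \emph{pure}. Its global sections then carry the nondegenerate Hermitian form $h(a,b)=(\kappa a(-z),b(z))$. If $h$ is positive definite, $\cH$ is \emph{polarized}, and evaluation of global sections gives a metric on every fiber. Purity is an open condition, and the signature of $h$ is locally constant.

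Write $\cH(t)$ for the pullback under $z\mapsto e^{-t}z$. Whether it is pure or polarized depends only on $\re t$. We use three known facts.

\begin{enumerate}
\item[(T1)] A variation of polarized TERP structures is a harmonic bundle \cite{hertling}. Hence, for fixed $|z|=1$, the norm of a flat section is plurisubharmonic on the base \cite{simpson}. For the variation $\cH(t)$ with $t$ real, in a suitable unitary frame, flat sections satisfy
\[
\partial_ts=-(z^{-1}\mathcal U+z\,\mathcal U^\dagger)s,
\]
where $\mathcal U(t)$ is the leading term of the connection on $\cH(t)$.
\item[(T2)] If $\cH$ is polarized on $[t-\delta,t+\delta]$ with $\delta\le1$, then $\|\mathcal U(t)\|\le C(\lambda+\delta^{-1})$. Here $\lambda$ is the spectral radius of $\mathcal U(t)$, and $C$ depends only on the rank. This is Simpson's main estimate \cite{simpson}, \cite[\S2]{moch-fam}.
\item[(T3)] If $\cH(t)$ is polarized for all $t\gg0$, then $\cH$ is a mixed TERP structure \cite[\S9]{moch}, in the sense of \cite[\S9]{HS}. In particular, consider a block with trivial monodromy. The filtration of its solution space by leading Laurent coefficients is the Hodge filtration of a pure Hodge structure, polarized by the pairing.
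\end{enumerate}

\section{The polarized locus}\label{sec-pol}

Let $Y$ be convergent, and let $\Pol\subset D$ be the open set where the TERP structure on $\sH(Y)$ is polarized. This section provides tools for showing that Euler orbits stay in $\Pol$.

\subsection{Pseudoconvexity}
The first lemma is due to Iritani \cite{Ir-tt}. We recall its proof, since the same rescaling is used later.

\begin{lemma}\label{lem-UV}
We have $\tau_1-R\omega\in\Pol$ for $R\gg0$, uniformly for $\tau_1$ and the ample real class $\omega$ in compact sets.
\end{lemma}

\begin{proof}
Apply the constant gauge transformation $R^{-\mu}$. The quantum corrections are exponentially small in $R$. Multiplication by a fixed class of positive degree is conjugated to $O(R^{-1})$. So the space of real flat sections converges to
\begin{equation}\label{eq-sl2}
z^{-\mu}e^{\omega}(2\pi i)^{\deg/2}\,\sH(Y)_\bR ,
\end{equation}
up to the scalar factor $e^{-\tau_0/z}$. This TERP structure is pure by hard Lefschetz, and polarized by the Hodge--Riemann relations.
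\end{proof}

All these points lie in one component of $\Pol$, which we denote by $\Omega_Y$.

\begin{lemma}\label{lem-convex}
The set $\Pol$ is pseudoconvex. For each $\rho>0$ there is a class $\omega_0$ such that
\[
\{\tau: -\re\tau_2-\omega_0\text{ is nef},\ \|\tau'\|\le\rho\}\subset\Omega_Y .
\]
\end{lemma}

\begin{proof}
Let $F(\tau,z)$ be a flat frame. Let $f(\tau)$ be the maximum of $\|F\|_h+\|F^{-1}\|_h$ over $z=e^{i\theta}$, $0\le\theta\le2\pi$. By (T1), $f$ is plurisubharmonic on $\Pol$.

Suppose $f$ is bounded along a sequence converging to $\tau\in D$. Write unitary frames of global sections in the standard trivialization. They and their inverses are bounded on the unit circle, hence on the disc, and by reflection on a larger disc. A subsequence converges to a unitary frame of global sections at $\tau$, so $\tau\in\Pol$. Thus $f$ tends to infinity at the boundary of $\Pol$ in $D$, and $\Pol$ is pseudoconvex.

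Now consider the set of $\tau_2$ such that $\tau_2+ib+\tau'\in\Pol$ for all $b\in\NS(Y)_\bR$ and $\|\tau'\|\le\rho$. It is open, by periodicity and compactness. It is an intersection of pseudoconvex sets, so it is a pseudoconvex tube. By Bochner's theorem its components are convex. One component contains a ray in every anti-ample direction, by Lemma~\ref{lem-UV}. That component is therefore stable under subtracting nef classes.
\end{proof}

\begin{lemma}\label{lem-hartogs}
Suppose that the forward Euler orbits of the points of a nonempty open subset of $\Omega_Y$ lie in $\Pol$. Then $\Omega_Y$ is stable under the forward Euler flow.
\end{lemma}

\begin{proof}
Let $O\subset\Omega_Y$ be the interior of the set of points whose forward orbit lies in $\Pol$. It suffices to show that $O$ is closed in $\Omega_Y$.

Any point $\tau$ sufficiently near a given point of $\overline O\cap\Omega_Y$ is the center of a closed affine disc $\Delta\subset\Omega_Y$ whose boundary meets $O$. Choose $g$ holomorphic in $\Delta$ and continuous up to the boundary, with $\re g|_{\partial\Delta}$ nonnegative, nonzero, and supported in $O$. The discs $x\mapsto x(\lambda g(x))$ have boundary in $\Pol$ for all $\lambda\ge0$, and the disc for $\lambda=0$ lies in $\Pol$. By pseudoconvexity they all lie in $\Pol$. Since $\re g(\tau)>0$, the forward orbit of $\tau$ lies in $\Pol$.
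\end{proof}

\subsection{Gluing}
Fix distinct numbers $u_1,\dots,u_k$ and two opposite half-planes that are generic for them. Enlarge these slightly to sectors $\Sigma_\pm$ such that $|\re((u_i-u_j)/z)|\ge c/|z|$ on $\Sigma_+\cap\Sigma_-$ for $i\ne j$, where $c>0$.

A \emph{gluing datum} consists of TERP structures $\tH$ and $\cH=\bigoplus\cH_j$, and flat real isomorphisms $\Psi_\pm\colon\tH\to\cH$ over $\Sigma_\pm$, subject to the following conditions. The maps $\Psi_\pm$ and their inverses are bounded near $0$. We have $(\Psi_-a,\Psi_+b)=(a,b)$. For $J=\Psi_+\Psi_-^{-1}$, the component $\cH_j\to\cH_i$ of $J-1$ vanishes unless $\re((u_i-u_j)/z)>0$.

\begin{lemma}\label{lem-glue}
Given the ranks and a constant $C_0$, there are $\epsilon>0$ and $t_0\ge3$ with the following property. Consider a gluing datum such that:
\begin{itemize}
\item the eigenvalues of the leading term of $\cH_j$ are within $\epsilon$ of $u_j$;
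\item each $\cH_j(t)$ is polarized for $-1\le t\le t_0+1$;
\item $\|J-1\|\le C_0$ for $|z|\le1$, in the metric of $\cH(0)$.
\end{itemize}
Then the following hold.
\begin{enumerate}
\item If all $\cH_j(t)$ are polarized for $t\ge0$, then $\tH(t)$ is pure for $t\ge t_0$.
\item If $\tH(t)$ is polarized for $t\ge0$, then so are all $\cH_j(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The twistor bundles of $\tH(t)$ and $\cH(t)$ are obtained from one another by regluing along a circle through $0$ and $\infty$. Regluing a trivial bundle by a smooth matrix function at distance less than $1$ from the identity gives a trivial bundle, since the associated Toeplitz operator is invertible. If the function is $C^1$-close to the identity, its Birkhoff factors are uniformly close to the identity.

Put $w=|z|+|z|^{-1}$. In case (2), (T2) gives $\|\widetilde{\mathcal U}(t)\|\le C_1e^t$ for $t\ge1$, where $C_1$ depends only on the ranks and the $u_j$. Choose $\delta\le1$ with $16e^2C_1\delta\le c$.

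Suppose that $\cH$ is polarized on $[-1,T]$. Apply (T2) to $\cH_j$ twisted by $e^{u_j/z}$. For $0\le t\le T-\delta$ it gives $\|\mathcal U_j(t)-e^tu_j\|\le C(\epsilon e^t+\delta^{-1})$. Each component of $J-1$ is flat. Integrating (T1), and using the real structure for $|z|\ge1$, we obtain
\[
\|J-1\|_{\cH(t)}\le C'\exp\bigl(-w\,[\,c(e^t-1)-2C(\epsilon e^t+t/\delta)\,]\bigr).
\]
For $\epsilon$ small and $t_0$ large, it follows that
\begin{equation}\label{eq-small}
\|J-1\|_{\cH(t)}\le C'\exp(-ce^tw/2)\qquad(t_0\le t\le T-\delta).
\end{equation}
This proves (1).

For (2), suppose that $T\ge t_0+1$. By \eqref{eq-small} and Cauchy's estimates, $J$ is $C^1$-close to the identity at time $T-\delta$. Its Birkhoff factors turn a unitary frame of $\cH(T-\delta)$ into a global frame of $\tH(T-\delta)$. The Gram matrix of this frame is close to the identity, because $\Psi_\pm$ preserve the real structures and pairings.

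Hence $\widetilde J=\Psi_-^{-1}\Psi_+$ satisfies \eqref{eq-small} at time $T-\delta$ in the metric of $\tH$, with $2C'$ in place of $C'$. Up to time $T+\delta$, (T1) shows that $\|\widetilde J-1\|$ grows by a factor of at most
\[
\exp(4\delta C_1e^{T+\delta}w)\le\exp(ce^{T-\delta}w/4).
\]
So this norm stays below $1$, and $\cH$ is pure on $[T-\delta,T+\delta]$. By continuity it is polarized there. Since $\delta$ is independent of $T$, repeating the argument proves (2).
\end{proof}

\section{Quantum connections and blowups}\label{sec-blowup}

We now collect the properties needed to define the invariant, and show that they pass through blowups in both directions.

\begin{definition}
A variety $Y$ is \emph{good} if:
\begin{enumerate}
\item[(G1)] it is convergent;
\item[(G2)] its blocks are regular singular and its Stokes decomposition is integral;
\item[(G3)] every block of rank $24$ on which $\chi$ is symmetric has K3 type;
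\item[(G4)] $\Omega_Y$ is stable under the forward Euler flow.
\end{enumerate}
\end{definition}

Let $\varphi\colon\tY\to Y$ be the blowup along $\iota\colon Z\hookrightarrow Y$, of codimension $r\in\{2,3,4\}$. Let $j\colon E\to\tY$ be the exceptional divisor, $\pi\colon E\to Z$ the projection, and $p=-[E]$. Let $\delta_1,\dots,\delta_r$ be the Chern roots of the normal bundle $\cN$. Fix an ample integral class $\omega$ on $Y$, and denote its pullbacks by the same letter.

\begin{theorem}\label{thm-blowup}
The variety $\tY$ is good if and only if $Y$ and $Z$ are good.
\end{theorem}

\subsection{Iritani's decomposition}
Give a curve class $\beta$ the Novikov weight $Q^{\omega\cdot\beta}q^{p\cdot\beta}$ on $\tY$, the weight $Q^{\omega\cdot\beta}$ on $Y$, and the weight $Q^{\omega\cdot\beta}q^{-c_1(\cN)\cdot\beta/(r-1)}$ on $Z$. Let $m$ run over $\{-1\}$, $\{-1,0\}$, or $\{-2,-1,0\}$, according as $r=2$, $3$, or $4$. Put $x_m=e^{-\pi i(2m+1)}q$.

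\begin{theorem}[{\cite[Theorem 5.18]{Ir-blowup}, \cite{Ir-notes}}]\label{thm-iritani}
There are an invertible formal change of variables $\ttau\mapsto\sigma=(\tau,(\varsigma_m))$ and an isomorphism
\[
\Psi=(\Psi_Y,(\Psi_m))\colon \mathrm{QDM}(\tY)\to\tau^*\mathrm{QDM}(Y)\oplus\bigoplus_m\varsigma_m^*\mathrm{QDM}(Z)
\]
of quantum connections with their pairings, defined over $\bC[z]((q^{-1/(2r-2)}))[[Q,\ttau]]$. They are homogeneous, preserve parity, and are equivariant for the Hodge group. At $Q=\ttau=0$,
\begin{gather*}
\tau=O(q^{-1}),\qquad
\varsigma_m=(r-1)x_m^{\frac1{r-1}}+\tfrac{\pi i(2m+1)}{r-1}c_1(\cN)+O(q^{-\frac1{r-1}}),\\
\Psi_Y(\varphi^*\alpha)=\alpha+O(q^{-1}),\qquad
\Psi_m(j_*\pi^*\gamma)=\tfrac{\pm i}{\sqrt{r-1}}\,x_m^{\frac{2-r}{2(r-1)}}\bigl(\gamma+O(q^{-\frac1{r-1}})\bigr).
\end{gather*}
\end{theorem}

Iritani takes $0\le m\le r-2$. Changing $m$ by $r-1$ only changes a sign and translates $\varsigma_m$ by $2\pi i\,c_1(\cN)$.

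By homogeneity we may set $q=1$, and then $\Psi$ is a formal power series in $z$, $Q$, and $\ttau$. We restrict to Hodge parameters, and call $Q=\ttau=0$ the \emph{base point}. The exponents there are $0$ and $u_m=(r-1)e^{-\pi i(2m+1)/(r-1)}$. The half-plane $-\pi/4\le\arg z\le3\pi/4$ is generic for them. Let $\Sigma_+$ and $\Sigma_-$ be slight enlargements of this half-plane and its opposite.

At the base point, $\Psi$ has unique flat lifts $\Psi^0_\pm$ over $\Sigma_\pm$. By uniqueness they commute with $\omega$ and are compatible with the pairings. Along $Q=0$ we normalize the sections $s(V)$ by removing the factor $Q^{-\omega/z}$.

\subsection{Comparison of lattices}
For $V\in K(Z)$ put $V_m=j_*(\pi^*V\otimes\cO_E(m))$. Orlov's blowup formula gives
\[
K(\tY)=\varphi^*K(Y)\oplus\bigoplus_m K(Z)_m ,
\]
and the inclusions preserve Euler forms and Hodge structures.

\begin{lemma}\label{lem-lattice}
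The map $\Psi^0_+$ sends $s(\varphi^*V)$ to $s(V)$ in the summand for $Y$. It sends $s(V_m)$ to $\pm s(V)$ in the $m$-th summand for $Z$.
\end{lemma}

\begin{proof}
At $Q=0$ only curves in the fibers of $\pi$ contribute. The mirror formula for the local model (see \cite[\S\S3--4]{SS}), with linearity over the cohomology of the base, gives
\begin{align}
L^{-1}\varphi^*\alpha&=\varphi^*\alpha\cdot q^{p/z}\sum_{k\ge0}q^k\frac{\prod_{\nu=0}^{k-1}(-p-\nu z)}{\prod_i\prod_{\nu=1}^k(p+\delta_i+\nu z)},\label{eq-J1}\\
L^{-1}j_*(p^l\pi^*\gamma)&=(zq\partial_q)^l\,j_*\Bigl(\pi^*\gamma\cdot q^{p/z}\sum_{k\ge0}(-q)^k\frac{\prod_{\nu=1}^{k}(p+\nu z)}{\prod_i\prod_{\nu=1}^k(p+\delta_i+\nu z)}\Bigr)\label{eq-J2}
\end{align}
for $0\le l\le r-2$. We also have
\[
\hG_\tY=\hG_Y\,\Gamma(1-p)\prod_i\frac{\Gamma(1+\delta_i+p)}{\Gamma(1+\delta_i)},\qquad
\pi_*g(p)=\sum\operatorname{Res}\frac{g(s)\,ds}{\prod_i(s+\delta_i)} .
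\]
By homogeneity, the limit $z\to0$ at $q=1$ is equivalent to the limit $q\to\infty$ at $z=1$, through $q=z^{-(r-1)}$. We work at $z=1$, where the adjoint of $L$ is $L^{-1}|_{z=-1}$.

When we pair a flat section with $\varphi^*\alpha$, the $k$-th term of \eqref{eq-J1} gives the residue near $s=-k$ of $\Theta(s)=q^{-s}\Gamma(-s)\prod_i\Gamma(s+\delta_i)$. For the class $V_m$ the integrand acquires the factor $(1-e^{2\pi is})e^{2\pi ims}$. Summing the residues gives
\begin{align*}
(2\pi)^{\frac n2}(s(\varphi^*V),\varphi^*\alpha)&=\int_Y\alpha\,\hG_Y\Ch V+\int_Z\iota^*(\alpha\Ch V)\,\hG_Z\,\frac1{2\pi i}\int_{\re s=1/2}\Theta(s)\,ds,\\
(2\pi)^{\frac n2}(s(V_m),\varphi^*\alpha)&=2\pi i\int_Z\iota^*\alpha\;\hG_Z\Ch(V)\,\mathsf G(x_m).
\end{align*}
Here $\mathsf G(x)=G^{r,0}_{1,r}(x\mid 1;\delta_1,\dots,\delta_r)$ is the Meijer function with integrand $x^{-s}\prod_i\Gamma(s+\delta_i)/\Gamma(1+s)$. By \eqref{eq-J2}, the pairings with $j_*(p^l\pi^*\gamma)$ are obtained from the integrals over $Z$ by replacing $\iota^*\alpha$ with $\gamma$ and applying $\pm(q\partial_q)^{l+1}$.

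By Stirling's formula, the integral of $\Theta$ and its $q\partial_q$-derivatives are $O(|q|^{-1/2})$ for $|\arg q|<(r+1)\pi/2$. Barnes' expansion \cite[\S5.7]{luke} is
\[
\mathsf G(x)=\frac{(2\pi)^{(r-2)/2}}{\sqrt{r-1}}\;e^{-(r-1)x^{1/(r-1)}}\,x^{\frac{c_1(\cN)-r/2}{r-1}}\bigl(1+O(x^{-\frac1{r-1}})\bigr).
\]
It holds for $|\arg x|<3\pi/2$ if $r=2$, and for $|\arg x|<r\pi$ if $r>2$. For our values of $r$ and $m$, all these sectors contain the image of $-\pi/4\le\arg z\le3\pi/4$. So $s(\varphi^*V)$ and $e^{u_m/z}s(V_m)$ have moderate growth there, and $\Psi^0_+$ sends the two sections into the asserted summands.

The flat sections of those summands are $e^{-\tau}b$ and $e^{-\varsigma_m}q^{c_1(\cN)/(r-1)}b$, for constant classes $b$. To find $b$, pair with $\varphi^*\alpha$ in the first case and with $j_*\pi^*\gamma$ in the second. Then compare leading terms with Theorem~\ref{thm-iritani}. This gives $b=(2\pi)^{-n/2}\hG_Y\Ch V$ and $b=\pm(2\pi)^{-(n-r)/2}\hG_Z\Ch V$, respectively.
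\end{proof}

\subsection{Convergence}
On each side of Theorem~\ref{thm-iritani}, consider the power series solution of
\begin{equation}\label{eq-M}
dM=-z^{-1}(d\tau\star)M-z^{-1}\bigl((\omega\star)M-M\omega\bigr)\frac{dQ}Q
\end{equation}
which equals $1$ at the base point. Call it $\tM(Q,\ttau)$ for $\tY$, and $M(Q,\sigma)$ for the direct sum. Its Taylor coefficients are polynomials in $z^{-1}$, and it equals $1$ at $z=\infty$. Its coefficient of $z^{-1}$ determines the quantum product by differentiation. Applied to the unit, that coefficient gives the parameter up to sign and a constant. By uniqueness of solutions,
\begin{equation}\label{eq-birk}
\Psi\,\tM=M\,\Psi|_{Q=\ttau=0}.
\end{equation}
This formal Birkhoff factorization is the one in \cite[\S5.8]{Ir-blowup}.

\begin{lemma}\label{lem-growth}
For each of $\tY$, $Y$, and $Z$, convergence is equivalent to convergence of the solution of \eqref{eq-M} near the base point. In that case, for every $\epsilon>0$ we have $\|M^{\pm1}\|=O(e^{\epsilon/|z|})$, uniformly on some neighborhood of the base point.
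\end{lemma}

\begin{proof}
For $z\ne0$, equation \eqref{eq-M} has a logarithmic pole with nilpotent residue. So $M$ converges exactly when the product does.

For $Y$ and $Z$, the coefficient of $Q^d$ in the product is a polynomial of degree $O(d+1)$ in $e^{\pm\tau_2}$ and $\tau'$, by the dimension axiom. For $\tY$, the coefficient of $Q^d(\ttau')^a$ is a Laurent polynomial of degree $O(d+|a|+1)$ in $e^{\ttau_2}$, since $c_1(\tY)$ is relatively ample. The coefficients of a polynomial of degree $k$ are bounded by $C^k$ times its supremum on a fixed ball. This gives the equivalence.

In the $\tau$ directions the growth bound is Gronwall's inequality. In the $Q$ direction, the recursion for the Taylor coefficients shows that $M^{\pm1}$ is bounded for $|Q|\le|z|^{2n+2}$ and $z$ small. Put $y=|Q|^{1/(n+1)}$. Conjugating $\omega\star=\omega\cup{}+O(Q)$ by $y^{\deg/2}$ makes it $O(y)$. Apply Gronwall's inequality to $y^{\deg/2}MQ^{-\omega/z}$, starting from $|Q|=|z|^{2n+2}$. The result is $\|M^{\pm1}\|\le C|z|^{-C}e^{Cy/|z|}$.
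\end{proof}

\begin{lemma}\label{lem-RH}
Let $g_\pm(z)$ be invertible holomorphic matrices on $\Sigma_\pm$ with a common invertible asymptotic expansion at $0$, and with $g_+-g_-=O(e^{-c/|z|})$. Let $M(v,z)$ be invertible and holomorphic for $v$ near $0$ and $z\in\bP^1\setminus\{0\}$. Assume that $M(0,z)=1$ and $\|M^{\pm1}\|=O(e^{c/(3|z|)})$. Then for small $v$ there is a factorization
\[
M(v,z)\,g_\pm(z)=g_\pm(v,z)\,M'(v,z),
\]
holomorphic in $v$. Here $M'$ is invertible and holomorphic on $\bP^1\setminus\{0\}$ with $M'(v,\infty)=1$, and the $g_\pm(v,\cdot)$ have a common invertible asymptotic expansion at $0$.
\end{lemma}

\begin{proof}
Set $X_\infty=(M')^{-1}$ on $|z|>1/2$, and $X_\pm=g_\pm(z)^{-1}g_\pm(v,z)$ on $\Sigma_\pm\cap\{|z|<1\}$. We must solve
\[
X_\pm=(g_\pm^{-1}Mg_\pm)X_\infty,\qquad X_+=(g_+^{-1}Mg_+g_-^{-1}M^{-1}g_-)X_- .
\]
The transition matrices form a cocycle which is trivial at $v=0$. The last one is $1+O(|v|e^{-c/(3|z|)})$, by the Schwarz lemma.

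A partition of unity gives a smooth solution. It reduces the problem to an equation $\bar\partial X=\beta X$ on $\bP^1$, where $\beta$ is smooth, flat at $0$, holomorphic in $v$, and $O(|v|)$. For small $v$ this is solved by iterating the Cauchy transform. Since $\beta$ is flat at $0$, the Taylor series of $X$ there involves only $z$. Finally, the factorization itself extends $M'$ to all $z\ne0$.
\end{proof}

\begin{proposition}\label{prop-analytic}
The variety $\tY$ is convergent if and only if $Y$ and $Z$ are. In that case $\sigma(Q,\ttau)$ converges near the base point. The maps $\Psi_\pm=M\Psi^0_\pm\tM^{-1}$ then form a gluing datum between the connection of $\tY$ at $\ttau+\omega\log Q$ and the direct sum at $\sigma+\omega\log Q$. Moreover $\Psi_+$ acts on lattices as in Lemma~\ref{lem-lattice}.
\end{proposition}

\begin{proof}
If $Y$ and $Z$ are convergent, apply Lemma~\ref{lem-RH} to $M$ and $\Psi^0_\pm$. If $\tY$ is convergent, apply it to $\tM$ and $(\Psi^0_\pm)^{-1}$.

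Expand the factorization in $v$. By induction, the Taylor coefficients of $M'$ have moderate growth at $0$, so they are polynomials in $z^{-1}$. Formal Birkhoff factorizations over $\bC((z))[[v]]$ with a given value at $v=0$ are unique. By \eqref{eq-birk}, $M'$ is therefore the solution on the other side, composed with Iritani's change of variables. Its coefficient of $z^{-1}$ shows that this change of variables converges. The inverse function theorem and Lemma~\ref{lem-growth} give the first assertion.

In both cases $\Psi_\pm^{\pm1}$ are bounded near $0$ and have asymptotic expansions. Flat sections are obtained from those at the base point by applying $\tM Q^{-\omega/z}$ or $MQ^{-\omega/z}$. So $\Psi_\pm$ are flat, and Lemma~\ref{lem-lattice} persists. They respect the pairings. In particular $\Psi_-$, being the adjoint inverse of $\Psi_+$, is also real. Finally $J=MJ^0M^{-1}$, where $J^0=\Psi^0_+(\Psi^0_-)^{-1}$. It has the required form because $M$ is block diagonal.
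\end{proof}

\subsection{Proof of Theorem~\ref{thm-blowup}}
Proposition~\ref{prop-analytic} settles (G1). For fixed small $Q\ne0$, the map $\ttau\mapsto\sigma$ is open. Over the resulting open sets, $\Psi_+$ identifies the blocks and Stokes decomposition of $\tY$ with those of $Y$ and the $r-1$ copies of $Z$. It is compatible with the lattices. Since (G2) and (G3) can be checked on any nonempty open set, they are settled too.

For (G4) we apply Lemma~\ref{lem-glue} to the Hodge summands, at points with
\begin{equation}\label{eq-corner}
Q=e^{-R},\qquad\|\ttau\|<e^{-R},\qquad R\gg0 .
\end{equation}
Define a grading $\mathsf w$ on $H(\tY)$ as follows. It is $k-n/2$ on $\varphi^*H^{2k}(Y)$. It is $k-(n-r)/2$ on $j_*(p^l\pi^*H^{2k}(Z))$, for $0\le l\le r-2$. On the direct sum put $\mathsf w=\mu$. On each side, $\omega$ satisfies hard Lefschetz for $\mathsf w$. Hence an operator $T$ commuting with $\omega$ preserves the associated weight filtration. It follows that $R^{-\mathsf w}TR^{\mathsf w}$ converges to the weight zero part of $T$ as $R\to\infty$.

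Apply the gauge transformation $R^{-\mathsf w}$ on both sides. By the proof of Lemma~\ref{lem-UV}, the summands of $\cH$ converge to polarized TERP structures, uniformly on bounded time intervals. Their eigenvalues converge to $0$ and the $u_m$. The Schwarz lemma gives $J=J^0+O(e^{-R})$ on the overlaps, and $J^0$ commutes with $\omega$. So $\|J-1\|$ is bounded independently of $R$. The hypotheses of Lemma~\ref{lem-glue} therefore hold for large $R$.

Next we compute the limit of $\tH$. We have $\tM=1+O(e^{-R})$ locally uniformly in $z\ne0$. The classes $\delta_i$ and the positive degree classes of $Y$ raise $\mathsf w$. The weight zero part of $p$ vanishes on $\varphi^*H(Y)$. On the remaining summand, identified with $H(Z)\otimes\bC[p]/(p^{r-1})$, it is multiplication by $p$.

Thus the limit on $\varphi^*\sH(Y)$ is \eqref{eq-sl2} for $Y$. On the remaining summand, the series in \eqref{eq-J2} becomes
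\[
q^{p/z}\sum_k\frac{(-q)^k}{\prod_{\nu=1}^k(p+\nu z)^{r-1}},
\]
while $c_1(\tY)$ becomes $(r-1)p$, and $\hG_\tY$ becomes $\Gamma(1+p)^{r-1}\,\pi p/\sin\pi p$. The factors $\pi p/\sin\pi p$ and $e^{\pi ip}$ preserve the real structure. So this part of the limit is the tensor product of \eqref{eq-sl2} for $Z$ with the small quantum connection of $\bP^{r-2}$ at the Novikov parameter $-q$.

The small quantum connection of a projective space is polarized at every parameter. Indeed, it is the TERP structure of its Laurent polynomial mirror, with the lattice of thimbles \cite{Ir-int}, and Sabbah's theorem \cite{sabbah} applies. Hence the limit of $\tH(t)$ is pure for every $t$. So, given a bounded interval, $\tH(t)$ is pure on it for $R$ large.

By Lemma~\ref{lem-convex} and the relative ampleness of $c_1(\tY)$, we can choose $T$ such that the points \eqref{eq-corner} flow into $\Omega_\tY$ at time $-T$ for all large $R$. By purity, their orbits stay in $\Omega_\tY$ on $[-T,t_0]$. The parameters of the summands lie in $\Omega_Y$ and $\Omega_Z$.

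If $Y$ and $Z$ satisfy (G4), then Lemma~\ref{lem-glue}(1) shows that these orbits are pure, hence polarized, for all later times. Conversely, if $\tY$ satisfies (G4), then Lemma~\ref{lem-glue}(2) shows that the forward orbits of the summands are polarized. In either case we have an open set of such orbits, and Lemma~\ref{lem-hartogs} completes the proof. \qed

\section{Surfaces and cubic fourfolds}\label{sec-good}

\subsection{Centers of blowups}

\begin{proposition}\label{prop-surf}
Projective spaces and varieties of dimension at most two are good. Consequently, goodness is a birational invariant of fourfolds.
\end{proposition}

\begin{proof}
A point is good. For $\bP^n$, convergence is proved in \cite{Ir-conv} and (G2) in \cite{GGI}. All blocks have rank one, so (G3) is empty. Near $\tau=0$ the Stokes decomposition is a gluing datum with rank one summands. The orbit of $0$ is polarized, as recalled above, so nearby orbits are polarized on any given bounded interval. Lemmas~\ref{lem-glue}(1) and~\ref{lem-hartogs} give (G4).

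Let $S$ be a curve or surface with nef canonical class. By the dimension axiom its quantum product is the cup product. There is a single block, which is regular singular, so (G1) and (G2) hold. The forward Euler flow subtracts a nef class from $\tau_2$ and contracts $\tau'$. So (G4) follows from Lemmas~\ref{lem-convex} and~\ref{lem-hartogs}. If $\chi$ is symmetric and $S$ is a surface, then $c_1(S)=0$ in $H(S)$. The block is then $z^\mu e^{(\tau-\tau_0)/z}H(S)[[z]]$, which has K3 type with period
\begin{equation}\label{eq-K3}
\ell=[e^{\tau_2}]
\end{equation}
in the coordinates $\hG_S\Ch$. Thus $S$ is good.

Let $C\subset\bP^4$ be a smooth curve. Choose a smooth complete intersection surface $S\supset C$ with ample canonical class. Let $S'\cong S$ be its strict transform in $\mathrm{Bl}_C\bP^4$. Let $S''\subset\mathrm{Bl}_S\bP^4$ be the preimage of $C$, which is a ruled surface over $C$. Then
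\[
\mathrm{Bl}_{S'}\mathrm{Bl}_C\bP^4\cong\mathrm{Bl}_{S''}\mathrm{Bl}_S\bP^4,
\]
since both are the blowup of the ideal $I_CI_S$. The left side is good by Theorem~\ref{thm-blowup}. By the converse direction, $S''$ is good.

Every surface is related by blowups of points to one of the surfaces just treated, so it is good. The last assertion follows from weak factorization \cite{AKMW}.
\end{proof}

\subsection{Cubic fourfolds}
Let $X$ be a smooth cubic fourfold, and let $H_\pr\subset H^4(X,\bZ)$ be its primitive cohomology. At $\tau=0$, quantum multiplication by the hyperplane class kills $H_\pr$. On the five-dimensional ambient cohomology it has minimal polynomial $x^2(x^3-27)$ \cite{beau-q}. So $\mathcal E\star$ has three simple nonzero eigenvalues. It also has the eigenvalue $0$ with multiplicity $24$, and with nonzero nilpotent part.

\begin{lemma}\label{lem-cubic}
Suppose that $X$ is good and has a block whose lattice $\Lambda_X$ is even and unimodular of signature $(4,20)$. Then $\Lambda_X$ is Hodge isometric to the Mukai lattice of $X$, and it contains $H_\pr(-1)$ with orthogonal complement $A\cong A_2$. The period at $\tau=0$ is defined and lies in $A_\bC$.
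\end{lemma}

\begin{proof}
For general $\tau$ near $0$, the given block accounts for all $24$ eigenvalues near $0$. Hence $0\in D^\circ$.

By \cite[Proposition 2.3]{AT}, the classes in $K(X)$ with primitive Chern character form a copy of $H_\pr$, on which $\chi$ is the intersection form. At $\tau=0$ their flat sections are constant, so they form a primitive sublattice of $\Lambda_X$. Its complement is even and positive definite, of rank $2$ and discriminant $3$. So it is $A_2$. The unimodular gluing of $A_2$ and $H_\pr(-1)$ is unique up to Hodge isometry, so $\Lambda_X$ is the Mukai lattice.

At $\tau=0$ the polar part of $\cR_0$ has rank at most one. It lies in $A_\bC$, since the primitive summand has no pole. Suppose it were zero. Then $\cR_0\subset\Lambda_{X,\bC}[[z]]$, with equality because both modules are self-dual. The connection on $\cR_0$ would have no pole, contradicting the nonzero nilpotent part.
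\end{proof}

\begin{proposition}\label{prop-cubic}
A cubic fourfold $X$ of type $d$ satisfies the hypotheses of Lemma~\ref{lem-cubic}.
\end{proposition}

\begin{proof}
Let $X_0$ be a general cubic containing two disjoint planes. Its blowup along the planes is the blowup of $\bP^2\times\bP^2$ along a K3 surface \cite{hassett}. So $X_0$ is rational, hence good, and the block of that K3 surface is a block of $X_0$. Thus Lemma~\ref{lem-cubic} applies to $X_0$.

A deformation identifies the Gromov--Witten invariants and $K$-lattices of $X$ and $X_0$. The invariants are fixed by the monodromy group, which is Zariski dense in $\mathrm O(H_{\pr,\bC})$ \cite{beau-m}. Choose $g\in\mathrm O(H_{\pr,\bR})$ taking the primitive Hodge class of $X$ to a real multiple of a primitive Hodge class of $X_0$. This is possible because both have positive square. Extend $g$ by the identity on ambient classes.

Then $g\sH(X)\subset\sH(X_0)$, and $g$ identifies the quantum connection of $X$ with that of $X_0$ along $g\sH(X)$. It preserves real structures and pairings. This gives (G1). It also exhibits the TERP structure on $\sH(X)$ as an orthogonal summand of that on $\sH(X_0)$. With Lemma~\ref{lem-hartogs}, this gives (G4).

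Near $\tau=0$ both varieties have exactly four blocks. So the blocks of $X$ are regular singular, and the block of rank $24$ has simple poles with polar part of rank one. That polar part is ambient at $\tau=0$. Hence it comes from the summand $\sH(X)$ for all nearby $\tau$. Finally, the Stokes decomposition at $\tau=0$ is deformation invariant, together with its lattices. This gives (G2), (G3), and the assertion about the lattice.
\end{proof}

\section{The birational invariant}\label{sec-inv}

Fix a cubic $X$ of type $d$, with $\Lambda$, $N$, $\mathfrak h$, $G$, and $B$ as in the introduction. Let $W$ be a good variety. A \emph{$\Lambda$-block} of $W$ is a block whose lattice is Hodge isometric to $\Lambda$.

\subsection{The Abel--Jacobi map}
By (G3), a $\Lambda$-block has a period $\ell_u\in\bP(N_\bC)$, well defined up to $G$. At a point of $\Omega_W\cap D^\circ$ where the period is defined, (G4) allows us to apply (T3). It shows that $\ell_u$ is the first step of a polarized Hodge filtration on $N_\bC$. The line is isotropic, because the pairing on $\cR_u$ has no pole. Hence $\ell_u\in\mathfrak h$.

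Since half-planes are bounded domains, $\ell_u$ extends holomorphically to all of $\Omega_W\cap D^\circ$. Summing over the $\Lambda$-blocks gives a holomorphic map
\[
\Phi_W\colon\Omega_W\cap D^\circ\to\Pic(\overline B),\qquad\tau\mapsto\sum_u[\ell_u(\tau)].
\]
It is invariant under the Euler flow and under $2\pi i\NS(W)$, and it is independent of $\tau_0$.

\begin{lemma}\label{lem-ext}
The map $\Phi_W$ extends holomorphically to $\Omega_W$. Let $\omega_1,\dots,\omega_k$ be nef integral classes spanning $\NS(W)_\bQ$, and let $\rho$ and $\omega_0$ be as in Lemma~\ref{lem-convex}. Then
\begin{equation}\label{eq-chart}
(Q_1,\dots,Q_k,\tau')\mapsto\Phi_W\Bigl(-\omega_0+\sum_i\omega_i\log Q_i+\tau'\Bigr)
\end{equation}
extends holomorphically to the region $|Q_i|<1$, $\|\tau'\|<\rho$.
\end{lemma}

\begin{proof}
The quantum product is holomorphic in the $Q_i$. So in both cases the map is defined outside a hypersurface. Near a smooth point of this hypersurface, pass to a finite cyclic cover. We may then assume that the eigenvalues are single valued, and that each period has monodromy in a torsion free subgroup of finite index in $G$. By Borel's extension theorem \cite{borel}, each period extends to a map to $\overline B$.

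So the sum extends continuously, hence holomorphically, across the smooth part of the hypersurface. A map to a complex torus extends across analytic sets of codimension two, by lifting locally to the universal cover and applying Hartogs' theorem.
\end{proof}

Define $a(W)$ to be the value of \eqref{eq-chart} at the origin. Changing $\omega_0$ only rescales the $Q_i$. Adding further nef classes gives a map whose value at $Q_1=\dots=Q_k=0$ is independent of the new variables, for the same reason. So $a(W)$ is independent of the choices.

\begin{lemma}\label{lem-limit}
If $\omega$ is ample, then $\Phi_W(\tau_1-R\omega)\to a(W)$ as $R\to\infty$, locally uniformly in $\tau_1$. If $W=\tY$ and $\omega$ is the pullback of an ample class on $Y$, then $\Phi_W(-R\omega)\to a(W)$.
\end{lemma}

\begin{proof}
For the first assertion, choose the $\omega_i$ so that $\omega$ is a positive combination of them. The limit is the value of \eqref{eq-chart} at $(0,\tau_1')$. The Euler flow contracts $\tau_1'$ to $0$, so this value is $a(W)$.

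For the second, choose such classes on $Y$, pull them back, and add one ample class $\tilde\omega$ on $\tY$. We have $c_1(\tY)=b\tilde\omega+\varphi^*\eta$ with $b>0$. By Euler invariance, the limit is unchanged when $-R\omega$ is replaced by $-R\omega-Tc_1(\tY)$ with $T$ large. It is then the value of \eqref{eq-chart} at a point where the variable for $\tilde\omega$ is a constant times $e^{-bT}$ and all other coordinates vanish. Now let $T\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-invariant}}
By Propositions~\ref{prop-surf} and~\ref{prop-cubic}, every fourfold birational to $X$ is good. For a blowup of good varieties, Proposition~\ref{prop-analytic} gives
\[
\Phi_\tY(\ttau-R\omega)=\Phi_Y(\tau-R\omega)+\sum_m\Phi_Z(\varsigma_m-R\omega),
\]
where $\tau$ and $\varsigma_m$ are evaluated at $(e^{-R},\ttau)$. This holds for general small $\ttau$, hence for $\ttau=0$. By Lemma~\ref{lem-limit},
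\begin{equation}\label{eq-add}
a(\tY)=a(Y)+(r-1)\,a(Z).
\end{equation}

Points, curves, and surfaces with $p_g=0$ have no $\Lambda$-block. By \eqref{eq-add}, any other surface has the same invariant as its minimal model $S$, whose only block has lattice $K(S)$. If this is not a $\Lambda$-block, then $a(S)=0$. If it is, then the classes of a point and of $\cO_S$ span a hyperbolic plane in $N$. By \eqref{eq-K3}, the period tends to the cusp defined by the point class. So $a(S)$ is a standard cusp.

Weak factorization now shows that $a(W)-a(X)$ is a combination of standard cusps. The cubic $X$ has exactly one $\Lambda$-block. Its period is constant along the Euler orbit of $\tau=0$, which contains the large radius ray. Hence $a(X)=[P_X]$, where $P_X$ is the isotropic line in $A_\bC$ given by Lemma~\ref{lem-cubic}. \qed

\begin{lemma}\label{lem-torelli}
Let $X'$ be a smooth cubic fourfold birational to $X$. Then $a(X')=0$, or $a(X')=[P']$ for a point $P'\in B$. In the second case, $P'=P_X$ implies $X'\cong X$. The points $P_X$ and $P'$ are images of fixed points of elements of order $3$ in $G$.
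\end{lemma}

\begin{proof}
The cubic $X'$ has at most one $\Lambda$-block, since $\dim H(X')=27$. If it has one, Lemma~\ref{lem-cubic} applies and gives $a(X')=[P']$ as above.

If $P'=P_X$, there is a Hodge isometry $\Lambda_X\cong\Lambda_{X'}$ matching the periods. Since $A_\bC=\ell\oplus\bar\ell$, it restricts to a Hodge isometry of the primitive lattices. Then $X\cong X'$ by the Torelli theorem \cite{voisin}, \cite[Chapter 6]{huy-book}.

Finally, the rotation of $A_2$ of order $3$ acts trivially on its discriminant group. So it extends to $\Lambda$ by the identity on $A^\perp$, and it fixes the period.
\end{proof}

\section{Application to Fourier--Mukai partners}\label{sec-app}

The transcendental lattice $N^\perp\subset\Lambda$ has odd rank, so its only Hodge isometries are $\pm1$. Hence the image of $G$ in $\mathrm O(N)$ consists of the isometries acting by $\pm1$ on $N^\vee/N$. In particular it is a congruence subgroup.

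\subsection{Two Shimura curves}\label{ss-shimura}
Let $d=2n$ with $n=pp'$, where $p$ and $p'$ are distinct odd primes congruent to $2$ modulo $3$. The complement of $A_2$ in $N$ is $\langle-3d\rangle$. So the form $v^2/2$ on $N_\bQ$ is $x^2-xy+y^2-3nw^2$, which is anisotropic exactly at $p$ and $p'$.

We use the dictionary between ternary forms and quaternion orders \cite[Chapter 22]{voight}. The even Clifford algebra $\mathfrak O$ of $N$ has reduced discriminant $n$, so it is a maximal order. The group $\mathrm{SO}(N)$ is the normalizer of $\mathfrak O$ modulo scalars. The lattice $N\otimes\bZ_p$ is the orthogonal sum of a unimodular plane and a vector whose square has valuation one. From this one sees that units of $\mathfrak O_p$ act trivially on the $p$-part of $N^\vee/N$, while a uniformizer acts by $-1$. The same holds at $p'$.

It follows that $B=X^n/w_n$, where $X^n$ is the Shimura curve of discriminant $n$ and $w_n$ is the Atkin--Lehner involution. The curve $X^n$ has genus
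\[
1+\tfrac1{12}(p-1)(p'-1)-\tfrac14e_2-\tfrac13e_3,
\]
where $e_k$ counts elliptic points of order $k$. If $n\equiv1\pmod4$, then $w_n$ has $h(-4n)$ fixed points \cite{ogg}. The Riemann--Hurwitz formula gives the following values.
\[
\begin{array}{c|c|c|c|c|c|c}
d&n&e_2&e_3&g(X^n)&h(-4n)&g(B)\\\hline
170&5\cdot17&0&4&5&4&2\\
506&11\cdot23&4&4&17&4&8
\end{array}
\]

\subsection{Proof of Theorem~\ref{thm-main}}
Let $X'$ be a smooth cubic birational to $X$, and put $P=P_X$.

\emph{Suppose that $N$ contains no hyperbolic plane.} Then there are no standard cusps, so $a(X')=[P]$. By Lemma~\ref{lem-torelli}, this says that $[P']=[P]$. If the components of $\overline B$ have positive genus, it follows that $P'=P$ and $X'\cong X$. By \S\ref{ss-shimura}, this covers $d=170$ and $d=506$.

The genus is positive for all but finitely many $d$. Indeed, there are only finitely many conjugacy classes of congruence arithmetic Fuchsian groups of genus zero \cite{LMR}. The adjoint representation of each is absolutely irreducible. By the Jordan--Zassenhaus theorem, it has finitely many invariant lattices up to scaling. The scaling of the form on $N$ is fixed, because $N$ is even and represents $2$. So only finitely many lattices $N$ give genus zero.

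\emph{Suppose that $N\cong U\oplus\langle2n\rangle$, where $d=2n$.} Then $\overline B=X_0(n)/w_n$ \cite[Theorem 7.1]{dolgachev}. The group $\mathrm O(N)$ acts on this curve through Atkin--Lehner involutions, and the standard cusps are the translates of $\infty$. Since $\Gamma_0(n)$ has an elliptic element of order $3$, the level $n$ is odd. The Hecke operator $T_2$ commutes with the Atkin--Lehner involutions, and $T_2\infty=3\infty$. So $T_2-3$ kills every standard cusp.

The point $P$ comes from the elliptic curve with $j=0$. The automorphisms of that curve permute its three subgroups of order $2$ transitively, and preserve the level structure. Hence $T_2P=3P_2$, where $P_2$ has complex multiplication by $\bZ[\sqrt{-3}]$ and is not an elliptic point of order $3$. The same holds for $P'$.

Write $a(X')=e[P']$ with $e\in\{0,1\}$. Applying $T_2-3$ to Theorem~\ref{thm-invariant} gives the linear equivalence
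\[
3P_2+3eP'\sim3P+3eP'_2 .
\]
The gonality of $X_0(n)$ is at least $7n/800$ \cite{abramovich}. So the gonality of $\overline B$ exceeds $6$ when $n\ge1372$. The two divisors are then equal. This forces $e=1$ and $P'=P$, so $X'\cong X$. \qed

\subsection{Proof of Corollary~\ref{cor-main}}
Keep the notation of \S\ref{ss-shimura}, and let $\lambda\in A\cong A_2$ be a root. The binary lattice $\lambda^\perp\subset N$ has determinant $-4n$. Its even Clifford algebra is therefore a subring $\bZ[\sqrt n]\subset\mathfrak O$.

Since $p\equiv p'\equiv3\pmod4$, the equation $px^2-p'y^2=\pm1$ has an integer solution, by Legendre's theorem. The element $px+y\sqrt n$ has norm $\pm p$, so it normalizes $\mathfrak O$. It defines an isometry $g$ of $N$ which fixes $\lambda$. This isometry acts by $-1$ on the $p$-part of $N^\vee/N$ and by $+1$ on the $p'$-part.

The lattice $(gA)^\perp\subset\Lambda$ is isometric to $A^\perp$, and its Hodge classes form a copy of $\langle-3d\rangle$. By the description of the image of the period map \cite{laza,looijenga}, it is the primitive lattice of a smooth cubic $X'$, up to the sign of the form. The Mukai lattice of $X'$ is $\Lambda$. As $X$ is very general, $\cC_X\simeq\cC_{X'}$ by \cite[Theorem 1.5]{huy-K3}.

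The root $\lambda$ lies in both $A$ and $gA$. So $H^2(F(X),\bZ)$ and $H^2(F(X'),\bZ)$ are both Hodge isometric to $\lambda^\perp\subset\Lambda$ \cite{addington}. Hence $F(X)$ and $F(X')$ are birational \cite[\S9]{markman}.

Suppose that $X\cong X'$. Then some $f\in G$ satisfies $fA=gA$, so $g^{-1}f$ preserves $A$. It acts by $\pm1$ on $\langle-3d\rangle$. Since $3\nmid d$, it also acts by $\pm1$ on $N^\vee/N$. So does $f$, and hence so does $g$, which is a contradiction. Thus $X\not\cong X'$, and by Theorem~\ref{thm-main} the two cubics are not birational. \qed

\begin{thebibliography}{99}
\bibitem{abramovich} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Int. Math. Res. Not. (1996).
\bibitem{AKMW} D. Abramovich, K. Karu, K. Matsuki, and J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002).
\bibitem{addington} N. Addington, \emph{On two rationality conjectures for cubic fourfolds}, Math. Res. Lett. \textbf{23} (2016).
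\bibitem{AT} N. Addington and R. Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math. J. \textbf{163} (2014).
\bibitem{beau-m} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. \textbf{1194} (1986).
\bibitem{beau-q} A. Beauville, \emph{Quantum cohomology of complete intersections}, Mat. Fiz. Anal. Geom. \textbf{2} (1995).
\bibitem{borel} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. \textbf{6} (1972).
\bibitem{BFM} C. Brooke, S. Frei, and L. Marquand, \emph{Cubic fourfolds with birational Fano varieties of lines}, preprint (2024).
\bibitem{BM} C. Brooke and L. Marquand, \emph{Birational cubic fourfolds via an Enriques Cremona transformation}, arXiv:2609.10353.
\bibitem{cotti} G. Cotti, \emph{Degenerate Riemann--Hilbert--Birkhoff problems, semisimplicity, and convergence of WDVV-potentials}, Lett. Math. Phys. \textbf{111} (2021).
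\bibitem{dolgachev} I. Dolgachev, \emph{Mirror symmetry for lattice polarized K3 surfaces}, J. Math. Sci. \textbf{81} (1996).
\bibitem{dub} B. Dubrovin, \emph{Geometry and integrability of topological-antitopological fusion}, Comm. Math. Phys. \textbf{152} (1993).
\bibitem{FL} Y.-W. Fan and K.-W. Lai, \emph{New rational cubic fourfolds arising from Cremona transformations}, arXiv:2003.00366.
\bibitem{GGI} S. Galkin, V. Golyshev, and H. Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. \textbf{165} (2016).
\bibitem{guere} J. Gu\'er\'e, \emph{On the irrationality of cubic fourfolds}, arXiv:2603.04518; \emph{Integral Hodge structures and atoms of fourfolds}, arXiv:2610.40811.
\bibitem{hassett} B. Hassett, \emph{Cubic fourfolds, K3 surfaces, and rationality questions}, Lecture Notes in Math. \textbf{2172} (2016).
\bibitem{hertling} C. Hertling, \emph{$tt^*$ geometry, Frobenius manifolds, their connections, and the construction for singularities}, J. Reine Angew. Math. \textbf{555} (2003).
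\bibitem{HS} C. Hertling and C. Sevenheck, \emph{Nilpotent orbits of a generalization of Hodge structures}, J. Reine Angew. Math. \textbf{609} (2007).
\bibitem{huy-K3} D. Huybrechts, \emph{The K3 category of a cubic fourfold}, Compos. Math. \textbf{153} (2017).
\bibitem{huy-book} D. Huybrechts, \emph{The geometry of cubic hypersurfaces}, Cambridge University Press, 2023.
\bibitem{Ir-conv} H. Iritani, \emph{Convergence of quantum cohomology by quantum Lefschetz}, J. Reine Angew. Math. \textbf{610} (2007).
\bibitem{Ir-int} H. Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. \textbf{222} (2009).
\bibitem{Ir-tt} H. Iritani, \emph{$tt^*$-geometry in quantum cohomology}, arXiv:0906.1307.
\bibitem{Ir-blowup} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.
\bibitem{Ir-notes} H. Iritani, \emph{Notes on the decomposition theorem for blowups}, arXiv:2604.10028.
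\bibitem{JMM} A. Jacovskis, R. Meinsma, and R. Moschetti, \emph{The Verra involution on special cubic fourfolds}, arXiv:2610.32952.
\bibitem{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, and T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
\bibitem{laza} R. Laza, \emph{The moduli space of cubic fourfolds via the period map}, Ann. of Math. \textbf{172} (2010).
\bibitem{LMR} D. Long, C. Maclachlan, and A. Reid, \emph{Arithmetic Fuchsian groups of genus zero}, Pure Appl. Math. Q. \textbf{2} (2006).
\bibitem{looijenga} E. Looijenga, \emph{The period map for cubic fourfolds}, Invent. Math. \textbf{177} (2009).
\bibitem{luke} Y. Luke, \emph{The special functions and their approximations, I}, Academic Press, 1969.
\bibitem{markman} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Complex and differential geometry, Springer, 2011.
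\bibitem{moch} T. Mochizuki, \emph{Asymptotic behaviour of variation of pure polarized TERP structures}, arXiv:0811.1384; Publ. Res. Inst. Math. Sci. \textbf{47} (2011).
\bibitem{moch-fam} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. \textbf{9} (2016).
\bibitem{ogg} A. Ogg, \emph{Real points on Shimura curves}, Arithmetic and geometry I, Birkh\"auser, 1983.
\bibitem{openai} OpenAI, \emph{Irrational cubic fourfolds with geometric K3 categories}, preprint (2026), \url{github.com/openai/math}.
\bibitem{perry} A. Perry, \emph{Hochschild cohomology and group actions}, arXiv preprint (2018).
\bibitem{sabbah} C. Sabbah, \emph{Fourier--Laplace transform of a variation of polarized complex Hodge structure}, J. Reine Angew. Math. \textbf{621} (2008).
\bibitem{SS} Y. Shen and M. Shoemaker, \emph{Quantum spectrum and Gamma structure for standard flips}, arXiv:2502.08762.
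\bibitem{simpson} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990).
\bibitem{voight} J. Voight, \emph{Quaternion algebras}, Springer, 2021.
\bibitem{voisin} C. Voisin, \emph{Th\'eor\`eme de Torelli pour les cubiques de $\bP^5$}, Invent. Math. \textbf{86} (1986).
\end{thebibliography}

\end{document}
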